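\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\tilde a}
\newcommand{\tg}{\tilde g}
\newcommand{\tR}{\tilde R}
\newcommand{\tga}{\tilde\gamma}
\newcommand{\trho}{\tilde\rho}
\begin{document}

\title{\textbf{Sharp stability of peakons for the Degasperis-Procesi equation in the class of entropy solutions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The Degasperis-Procesi equation is a shallow water model with both peaked solitons and shock waves. Its peakons are known to be stable under sign conditions on the momentum density which exclude shocks. We prove that they are orbitally and asymptotically stable among entropy solutions, with no sign condition, if the initial perturbation is small in $L^2((1+x_+)^\theta dx)$ for some $\theta>1$. For $\theta=1$ we prove that they are unstable. In the stable case, a perturbation of size $\eps$ causes an $L^2$ deviation $O(\eps^{3/4})$, and this exponent is optimal. Under the earlier sign conditions the same estimate holds without a weight, replacing the known exponent $1/4$.
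\end{abstract}

\section{Introduction}

The Degasperis-Procesi (DP) equation
\[
y_t+uy_x+3u_xy=0,\qquad y=u-u_{xx},\qquad x\in\R,\ t>0,
\]
is an integrable model for shallow water waves \cite{D-H-H,D-P}, closely related to the Camassa-Holm (CH) equation \cite{C-H}. We work with its conservative form
\begin{equation}
u_t+\Big(\frac12u^2+P\Big)_x=0,\qquad P=\frac32\,p*u^2,\qquad p(x)=\frac12e^{-|x|}. \label{DP}
\end{equation}
For each $c>0$ it has the traveling wave $c\varphi(x-ct)$, $\varphi(x)=e^{-|x|}$, called a peakon. With $v=(4-\partial_x^2)^{-1}u$, smooth solutions conserve
\[
E_2(u)=\|u\|_X^2=\int_\R(4v^2+5v_x^2+v_{xx}^2)\,dx,\qquad E_3(u)=\int_\R u^3dx,
\]
and one has $\|u\|_X\le\|u\|_{L^2}\le2\|u\|_X$.

Smooth DP waves can break \cite{L-Y}, and they continue as solutions with shocks \cite{Co-K,Lu}. By an \emph{entropy solution} we mean a function $u\in C([0,\infty);L^2)$, bounded on each strip $[0,T]\times\R$, such that
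\[
\eta(u)_t+q(u)_x+\eta'(u)P_x\le0,\qquad q(s)=\int_0^s\sigma\eta'(\sigma)\,d\sigma,
\]
in distributions for every convex $\eta\in C^2(\R)$. Such solutions exist globally, for instance for all data in $L^1\cap BV$ \cite{Co-K}. They need not conserve $E_2$ or $E_3$.

Orbital stability of the DP peakons was proved by Lin and Liu \cite{L-L}, who extended the method of Constantin and Strauss \cite{C-S} for the CH equation. They assume $y_0\ge0$ and show that an initial error $\eps$ gives an error $O(\eps^{1/4})$ in $L^2$ for all time. Kabakouala simplified the proof \cite{Ka2} and treated trains of peakons \cite{Ka1}. Khorbatly and Molinet \cite{K-M} allowed $y_0$ to be a finite measure such that, for some $x_0$,
\begin{equation}
y_0\le0\ \text{ on }(-\infty,x_0),\qquad y_0\ge0\ \text{ on }(x_0,\infty). \label{sign}
\end{equation}
Their smallness condition depends on the total variation of $y_0$, and they do not improve the exponent $1/4$. We include the case $y_0\ge0$ in (\ref{sign}) by admitting $x_0=-\infty$. Asymptotic stability under sign conditions is due to Molinet \cite{Mo} and Khorbatly \cite{Kh}.

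All these results concern waves which never break. According to a recent preprint of Luo, Ye and Yin \cite{L-Y-Y}, a smooth wave breaks whenever $y_0$ is positive somewhere to the left of a point where it is negative. To go beyond (\ref{sign}) one must therefore deal with shocks, and we know of no earlier theorem on the stability of the peakon which does so.

It turns out that the sign condition can be replaced by mild decay in front of the wave. We use the following one-sided version of the Agmon-H\"ormander norm \cite{A-H}:
\[
\|w\|_B=\|w\|_{L^2(\R)}+\sum_{j\ge0}2^{j/2}\|w\|_{L^2(2^j,\infty)}.
\]
Summing a geometric series gives
\begin{equation}
\|w\|_B^2\le C_\theta\int_\R(1+x_+)^\theta w^2dx\qquad\text{for every }\theta>1. \label{weight}
\end{equation}
Our main result is the following.

\begin{theorem}[Stability]\label{th1}
There are absolute constants $\eps_0,C>0$ with the following property. Let $c>0$ and $0<\eps\le\eps_0$, and let $u$ be an entropy solution of (\ref{DP}) with $u(0)=u_0$. Assume one of the two conditions
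\begin{itemize}
\item[\rm(H1)] $\|u_0-c\varphi\|_B\le c\eps$;
\item[\rm(H2)] $\|u_0-c\varphi\|_{L^2}\le c\eps$, $y_0$ is a finite measure satisfying (\ref{sign}), and $u$ is the global solution of Lemma \ref{le-sign}.
\end{itemize}
Let $\xi(t)$ be a point where $v(t,\cdot)$ attains its maximum $M_1(t)$. Then for all $t\ge0$,
\[
\|u(t)-c\varphi(\cdot-\xi(t))\|_{L^2}\le Cc\,\eps^{3/4},\qquad \Big|M_1(t)-\frac c6\Big|\le Cc\,\eps .
\]
For $t\ge1/c$ the point $\xi(t)$ is unique, and
\[
\|u(t)-c\varphi(\cdot-\xi(t))\|_{L^\infty}\le Cc\,\eps^{1/2}.
\]
\end{theorem}

\begin{theorem}[Asymptotic stability]\label{th2}
In case {\rm(H1)} of Theorem \ref{th1} there is $c_*$ with $|c_*-c|\le Cc\eps$ such that, as $t\to\infty$,
\[
\frac{\xi(t)}t\to c_*,\qquad \|u(t)-c_*\varphi(\cdot-\xi(t))\|_{L^2(Cc\sqrt\eps\,t,\ \infty)}\to0 .
\]
\end{theorem}

Neither the exponents $3/4$ and $1/2$ nor the range $\theta>1$ can be improved.

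\begin{theorem}[Optimality and instability]\label{th3}
There is $\delta_*>0$ such that the following statements hold.

{\rm(i)} For all small $\eps>0$, the solution with $u_0=\varphi+\eps\varphi(\cdot-1)$ satisfies, at some time $t\ge1$ and for all $b\in\R$,
\[
\|u(t)-\varphi(\cdot-b)\|_{L^2}\ge\delta_*\eps^{3/4},\qquad \|u(t)-\varphi(\cdot-b)\|_{L^\infty}\ge\delta_*\eps^{1/2}.
\]

{\rm(ii)} There are Schwartz functions $w_n$ with
\[
\lim_{n\to\infty}\int_\R(1+|x|)\,|\partial_x^kw_n|^2dx=0\qquad\text{for every }k\ge0,
\]
such that the entropy solutions $u_n$ with initial values $\varphi+w_n$ satisfy
\[
\sup_{t\ge0}\ \inf_{b\in\R}\|u_n(t)-\varphi(\cdot-b)\|_{L^2}\ge\delta_* .
\]
\end{theorem}

\begin{remark}
Condition {\rm(H1)} involves no sign, no derivative and no smallness in $L^\infty$, so $u_0$ may contain large jumps. Condition {\rm(H2)} covers the small perturbations of a single peakon considered in \cite{Ka2,K-M,L-L}. For these, the exponent $1/4$ becomes $3/4$, the bound $O(\sqrt\eps)$ of \cite{L-L} for the height $M_1$ becomes $O(\eps)$, and nothing depends on the total variation of $y_0$. Unlike those of \cite{L-L}, our constants are not explicit.

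The data in Theorem \ref{th3} (i) satisfy both hypotheses, with $\eps$ replaced by a fixed multiple of $\eps$. By (\ref{weight}) and Theorem \ref{th3} (ii), smallness in $L^2((1+x_+)^\theta dx)$ guarantees orbital stability in $L^2$ if and only if $\theta>1$. In particular, if the sign condition is simply deleted, the peakon is unstable among entropy solutions, even for perturbations which are small in every $H^s$.
\end{remark}

Since shocks dissipate energy, the case (H1) cannot be treated by a Liapunov function built from $E_2$ and $E_3$. Our picture of what happens comes from Lundmark's explicit solutions \cite{Lu}. When a peakon meets a small antipeakon, the two merge into a shock peakon whose speed is the sum of their amplitudes. Thus the loss of speed is proportional to the negative mass absorbed, and this mass is not controlled by the $L^2$ norm.

To turn this picture into a proof we use the functions $2v+v_{xx}\pm3v_x$, which were introduced in \cite{L-L} for estimates at a fixed time. For strong solutions, Luo, Ye and Yin \cite{L-Y-Y} computed their evolution along characteristics and applied it to blow-up. Identity (\ref{at}) below is equivalent to their formulas. We show that for entropy solutions the positive parts, negative parts and squares of these functions satisfy local balance inequalities. The main new step is Lemma \ref{le-near}, which gives a functional of $L^1$ type just ahead of the crest, with different weights on the positive and negative parts. Its dissipation controls the total variation in time of $M_1$. It is driven by what arrives from the right, and this we estimate by a monotonicity argument of the kind introduced by Martel and Merle \cite{M-M} and used for the DP equation in \cite{Ka1,Mo}. The use of decay in front of a solitary wave goes back to Pego and Weinstein \cite{P-W}. Entropy estimates on the two sides of a moving curve were used for scalar shocks by Leger \cite{Le}.

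Section 2 collects the facts about entropy solutions that we need. Theorems \ref{th1} and \ref{th2} are proved in Section 3, and Theorem \ref{th3} in Section 4.

\bigskip
\noindent\textit{Notation.} We write $s_\pm=\max(\pm s,0)$. The letter $C$ denotes absolute constants. Differential inequalities in $t$ are understood after integration between two arbitrary times.

\section{Preliminaries}

We start with two known existence results.

\begin{lemma}\label{le-CK}\cite{Co-K}
If $u_0\in L^1\cap BV$, then (\ref{DP}) has a unique entropy solution in $L^\infty_{loc}([0,\infty);L^1\cap BV)$ with initial value $u_0$.
\end{lemma}

\begin{lemma}\label{le-sign}\cite{E-L-Y,K-M,Y}
Let $u_0\in L^2$, and let $y_0$ be a finite measure satisfying (\ref{sign}) with $-\infty\le x_0<\infty$. Then (\ref{DP}) has a unique solution $u\in C([0,\infty);H^1)\cap C^1([0,\infty);L^2)$ for which $y(t)$ has finite total variation, locally uniformly in $t$. It conserves $E_2$ and $E_3$, and $y(t)$ satisfies (\ref{sign}) with some $x_0(t)$ in place of $x_0$.
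\end{lemma}

By the chain rule, the solution in Lemma \ref{le-sign} is an entropy solution. The next lemma is a form of the Oleinik estimate of \cite{Co-K}.

\begin{lemma}\label{le-ol}
Let $u$ be an entropy solution, $0\le t_0<t$, and $|u|\le K$ on $[t_0,t]\times\R$. Then $u_x(t,\cdot)\le(t-t_0)^{-1}+2K$ in distributions.
\end{lemma}

\begin{proof}
Regard $F=-P_x$ as a given source. It is bounded, continuous and Lipschitz in $x$, with $F_x=\frac32u^2-P\le\frac32K^2$. By Kruzhkov's theory \cite{Da,Kr}, $u$ is the only bounded entropy solution of $u_t+uu_x=F$ with datum $u(t_0)$. It is the $L^1_{loc}$ limit of the smooth solutions obtained by mollifying $F$ and the datum and adding a viscosity $\nu\to0$. The slope $n$ of such a solution satisfies $n_t+un_x+n^2-\nu n_{xx}\le\frac32K^2$. Since $(t-t_0)^{-1}+2K$ is a supersolution, the maximum principle gives the claim.
\end{proof}

It follows that $u\in BV_{loc}((0,\infty)\times\R)$. Moreover, for every $t>0$ the limits $u(t,x\pm)$ exist, and $u(t,x-)\ge u(t,x+)$. One-sided slope bounds will be used through the following immediate fact.

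\begin{lemma}\label{le-int}
Let $w_x\ge-K$ on $\R$, and let $b>0$. If a one-sided limit of $w$ at $x_1$ equals $b$, then $w\ge b/2$ on $(x_1,x_1+\frac b{2K})$. If it equals $-b$, then $w\le-b/2$ on $(x_1-\frac b{2K},x_1)$. In particular $\|w\|_{L^\infty}^3\le8K\|w\|_{L^2}^2$, and this last bound also holds if $w_x\le K$.
\end{lemma}

We also need a version of the relative entropy inequality of Dafermos and DiPerna (see \cite{Da}).

\begin{lemma}\label{le-rel}
Let $u$ be an entropy solution, let $k(t,x)$ be bounded and Lipschitz on each strip, and put $W=k-u$. If $\eta\in C^2$ is convex, or if $\eta(s)$ is one of $s_+$, $s_-$, $s_-^2$, then
\begin{equation}
\eta(W)_t+\big(k\eta(W)-q(W)\big)_x\le k_x\big(\eta(W)-W\eta'(W)\big)+\eta'(W)(k_t+kk_x+P_x). \label{rel}
\end{equation}
For $\eta(s)=s_\pm$ we set $\eta'(0)=0$.
\end{lemma}

\begin{proof}
Let $\eta\in C^2$. Equation (\ref{DP}) gives
\[
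W_t+(k-W)W_x=k_t+kk_x+P_x-Wk_x
\]
for the diffuse parts of the derivatives. By the chain rule in $BV$ \cite[Theorem 3.96]{A-F-P}, the left side of (\ref{rel}) minus the right side is a measure carried by the jump set of $u$. Since $k$ is continuous, its density at a jump point is the entropy production of the pair $\eta(k-u)$, $k\eta(k-u)-q(k-u)$ with $k$ frozen. This is a convex entropy pair for the flux $u^2/2$, so the density is nonpositive. The remaining $\eta$ are limits of smooth convex functions whose derivatives converge pointwise and locally boundedly.
\end{proof}

Write any of these inequalities as $U_t+F_x\le H$. If $Y(t)$ is a Lipschitz curve and $\psi\ge0$ is Lipschitz, then
\begin{equation}
\frac d{dt}\int_Y^\infty\psi U\,dx\le\psi\,(F-\dot YU)\big|_{x=Y+}+\int_Y^\infty(\psi_tU+\psi_xF+\psi H)\,dx. \label{move}
\end{equation}
Here we assume that $\psi U$ is integrable in $x$, and that $\psi F$ and the last integrand are integrable on strips. To prove (\ref{move}), test with $\psi\min(1,(x-Y)_+/h)$, cut off at infinity, and let $h\to0$ by dominated convergence. On $(-\infty,Y)$ the same formula holds with the boundary term $-\psi(F-\dot YU)|_{x=Y-}$. If $U_t+F_x=H$, both formulas are equalities.

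Finally, we fix the weight $\Theta(x)=(1+e^{-x/2})^{-1}$. Its derivative $\Theta'=\frac12e^{-x/2}\Theta^2$ is even, and
\begin{equation}
0<\Theta'\le\tfrac12\Theta,\qquad e^{x/2}\Theta'\text{ is increasing},\qquad e^{-x/2}\Theta'\text{ is decreasing}. \label{Theta}
\end{equation}
Since $\Theta(x)\le e^{|x-x'|/2}\Theta(x')$, convolution with a kernel bounded by $Ce^{-|x|}$ is a bounded operator on $L^2(\Theta(x-r)dx)$, uniformly in $r$.

\section{Proof of stability}

Replacing $u$ by $c^{-1}u(t/c,x)$, we may assume $c=1$. Throughout this section $u$ is an entropy solution with
\[
w_0=u_0-\varphi,\qquad \|w_0\|_{L^2}\le\eps\le1 .
\]
The lemmas use neither (H1) nor (H2). Define
\begin{align*}
a&=6v+3v_x=3\int_x^\infty e^{2(x-x')}u\,dx', & g&=a-u, & R&=\int_x^\infty e^{x-x'}g^2dx',\\
\ta&=6v-3v_x=3\int_{-\infty}^xe^{2(x'-x)}u\,dx', & \tg&=\ta-u, & \tR&=\int_{-\infty}^xe^{x'-x}\tg^2dx'.
\end{align*}
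Then $g=2v+v_{xx}+3v_x$ and $\tg=2v+v_{xx}-3v_x$, and
\begin{equation}
a_x=3g-a,\qquad \ta_x=\ta-3\tg,\qquad R_x=R-g^2,\qquad \tR_x=\tg^2-\tR. \label{ax}
\end{equation}
Also $y=(1-\partial_x)(2-\partial_x)g=(1+\partial_x)(2+\partial_x)\tg$. Hence, when $y$ is a finite measure,
\begin{equation}
g(x)=\int_\R\big(e^{x-x'}-e^{2(x-x')}\big)_+\,y(dx'),\qquad \tg(x)=\int_\R\big(e^{x'-x}-e^{2(x'-x)}\big)_+\,y(dx'). \label{gy}
\end{equation}
For a peakon, therefore, $g$ and $\tg$ are nonnegative, $g$ vanishes to the right of the crest, and $\tg$ vanishes to the left of it.

\begin{lemma}\label{le-bal}
In the sense of distributions,
\begin{align}
g_t+\big(ag-\tfrac12g^2+\tfrac32R\big)_x&=0, \label{b0}\\
(g_+)_t+\big(ag_+-\tfrac12g_+^2\big)_x&\le\tfrac32g_+^2, \label{b+}\\
(g_-)_t+\big(ag_-+\tfrac12g_-^2\big)_x&\le\tfrac32(R-g_-^2), \label{b-}\\
(g^2)_t+\big(ag^2-\tfrac23g^3+aR\big)_x&\le0, \label{b2}\\
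(\tg^2)_t+\big(\ta\tg^2-\tfrac23\tg^3+\ta\tR\big)_x&\le0, \label{bt2}\\
(\tg_-^2)_t+\big(\ta\tg_-^2+\tfrac23\tg_-^3\big)_x&\le-\ta\tg_-^2. \label{bt-}
\end{align}
\end{lemma}

\begin{proof}
Since $P_{xx}=P-\frac32u^2$, we have $\frac12u^2+P=\frac13(4-\partial_x^2)P$. Thus $v_t=-\frac13P_x$, and
\[
a_t+P_x=\tfrac32u^2-(P+P_x),\qquad \ta_t+P_x=(P-P_x)-\tfrac32u^2 .
\]
In particular $v$ is $C^1$, and $a,\ta$ are Lipschitz on each strip. By (\ref{ax}),
\[
u^2=\tfrac13(1-\partial_x)a^2+g^2=\tfrac13(1+\partial_x)\ta^2+\tg^2 .
\]
As $P\pm P_x=\frac32(1\mp\partial_x)^{-1}u^2$, this gives
\begin{equation}
P+P_x=\tfrac12a^2+\tfrac32R,\qquad P-P_x=\tfrac12\ta^2+\tfrac32\tR. \label{P}
\end{equation}
Substituting $u=a-g=\ta-\tg$, we arrive at
\begin{equation}
a_t+aa_x+P_x=\tfrac32(g^2-R),\qquad \ta_t+\ta\ta_x+P_x=\tfrac32(\tR-\tg^2). \label{at}
\end{equation}

Now apply Lemma \ref{le-rel} with $k=a$. The choices $\eta=\pm s$, $s_+$, $s_-$ give (\ref{b0})--(\ref{b-}), because $R\ge0$. For $\eta=s^2$ the right side of (\ref{rel}) is $ag^2-3gR=-(aR)_x$, which gives (\ref{b2}). With $k=\ta$ and $\eta=s^2$ it is $-\ta\tg^2+3\tg\tR=-(\ta\tR)_x$. With $k=\ta$ and $\eta=s_-^2$ it is $-\ta\tg_-^2-3\tg_-\tR$. These give (\ref{bt2}) and (\ref{bt-}).
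\end{proof}

The next lemma takes care of the initial time interval. Set
\[
\tau(r)=\Big(\int_\R\Theta(x-r)w_0^2\,dx\Big)^{1/2}\le\eps .
\]

\begin{lemma}\label{le-short}
{\rm(i)} For $t\ge1$ we have $|u|\le C$ and $u_x\le C$.

{\rm(ii)} For $0\le t\le1$ and $r\in\R$, the function $w=u-\varphi(x-t)$ satisfies
\[
\|w(t)\|_{L^2}\le C\eps,\qquad \int_\R\Theta(x-r)w(t,x)^2dx\le C\tau(r)^2 .
\]
\end{lemma}

\begin{proof}
(i) By Plancherel's theorem $\int_\R g^2=E_2(u)$. Thus $E_2$ is nonincreasing by (\ref{b2}), and $\|u(t)\|_{L^2}\le C$. Put $\hat t=\min(t,1)$ and
\[
\Lambda=\sup_{0<t\le T}\hat t^{1/3}\|u(t)\|_{L^\infty}<\infty .
\]
Lemma \ref{le-ol} with $t_0=t-\hat t/2$ gives $\hat t\,u_x\le2+3\Lambda$ for $t\le T$. Lemma \ref{le-int} then gives $\Lambda^3\le C(2+3\Lambda)$. Hence $\Lambda\le C$ for every $T$.

(ii) Use Lemma \ref{le-rel} with $k=\varphi(x-t)$ and $\eta=s^2$. Since $k$ solves (\ref{DP}),
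\[
(w^2)_t+\big(kw^2+\tfrac23w^3\big)_x\le-k_xw^2-3w\;p'*\big((u+k)w\big).
\]
For $\omega=1$ and for $\omega=\Theta(\cdot-r)$ we obtain
\[
\frac d{dt}\int\omega w^2\le C(1+\|u(t)\|_{L^\infty})\int\omega w^2\le Ct^{-1/3}\int\omega w^2 ,
\]
and Gronwall's inequality applies.
\end{proof}

Let $d(t)=\inf_b\|u(t)-\varphi(\cdot-b)\|_X$. This function is continuous, and $d\le C\eps$ on $[0,1]$. The following identities are those of \cite{L-L}, with the line divided at one point only, as in \cite{Ka2}.

\begin{lemma}\label{le-static}
Fix $t$ with $d(t)<\|\varphi\|_X$. Then $v$ attains a positive maximum, say at $\xi$. Put $\alpha=6v(\xi)$ and
\[
(A,G)=(a,g)\ \text{ for }x>\xi,\qquad (A,G)=(\ta,\tg)\ \text{ for }x<\xi .
\]
Then $a(\xi)=\ta(\xi)=\alpha$, and
\begin{gather}
E_2(u)=\frac{\alpha^2}3+\int_\R G^2,\qquad E_3(u)=\frac{2\alpha^3}3+\int_\R(3A-G)G^2, \label{E}\\
d^2=\|u-\varphi(\cdot-\xi)\|_X^2=\frac{(\alpha-1)^2}3+\int_\R G^2. \label{d}
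\end{gather}
\end{lemma}

\begin{proof}
Since $\varphi-\varphi''$ is twice the Dirac mass,
\[
\|u-\varphi(\cdot-b)\|_X^2=E_2(u)-4v(b)+\tfrac13,\qquad \|\varphi\|_X^2=\tfrac13 .
\]
So $v$ is positive somewhere, and the infimum defining $d$ is attained exactly at the maximum points of $v$. At such a point $v_x=0$. If $e$ denotes the integrand of $E_2$, then
\[
g^2=e+(4vv_x+6v^2+3v_x^2)_x,\qquad \tg^2=e+(4vv_x-6v^2-3v_x^2)_x .
\]
By (\ref{ax}) we also have $(3a-g)g^2=u^3+\frac13(a^3)_x$ and $(3\ta-\tg)\tg^2=u^3-\frac13(\ta^3)_x$. Integration gives (\ref{E}), and (\ref{d}) follows.
\end{proof}

In the next four lemmas we assume that, for some $T>1$,
\begin{equation}
d(t)\le\delta\quad\text{for }1\le t\le T,\qquad \eps\le\delta\le\delta_0, \label{boot}
\end{equation}
where $\delta_0$ is a sufficiently small absolute constant. The constants $C$ do not depend on $\delta$ or $T$. We put $\ell=1/10$ and use $z=x-\xi(t)$ as the space variable when convenient. The relevant values at the crest are
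\[
\gamma=g(t,\xi+),\quad \tga=\tg(t,\xi-),\quad \rho=R(t,\xi),\quad \trho=\tR(t,\xi),\quad S=\gamma^2+\rho+\trho .
\]
Since $u$ can only jump downwards,
\begin{equation}
\tga\le\gamma . \label{jump}
\end{equation}

\begin{lemma}\label{le-mod}
On $[1,T]$ the point $\xi(t)$ is unique and depends on $t$ in a Lipschitz way. Moreover $|\xi(1)-1|\le\ell/2$ and $\xi(t)\ge3t/4$. With $\kappa=C\delta^{2/3}$ we have
\begin{gather}
|\alpha-1|,\quad|\dot\xi-1|,\quad|G|,\quad|A-e^{-|z|}|\ \le\ \kappa, \label{small}\\
G_z\ge-C,\qquad \alpha-A\ge\tfrac14\min(|z|,1). \label{shape}
\end{gather}
Finally, with $\beta=\dot\xi-\alpha$, for almost every $t$,
\begin{equation}
\dot\alpha=\tfrac32(\trho-\rho),\qquad |\beta|\le2S,\qquad \beta\le2\tga^2 . \label{mod}
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be any maximum point. By (\ref{d}) and Lemmas \ref{le-int} and \ref{le-short} (i),
\begin{equation}
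\|u-\varphi(\cdot-\xi)\|_{L^\infty}\le Cd^{2/3}. \label{Linf}
\end{equation}
This implies the bounds in (\ref{small}) other than the one on $\dot\xi$. The function $A$ is Lipschitz and $G=A-u$, so $G_z\ge-C$. For $|z|\le1$ we have $\operatorname{sgn}(z)A_z=3G-A\le4\kappa-e^{-1}\le-\frac14$. For $|z|\ge1$ we have $\alpha-A\ge1-e^{-1}-2\kappa$. This proves (\ref{shape}).

By (\ref{Linf}), $v$ is within $C\delta^{2/3}$ of $\frac13e^{-|z|}-\frac16e^{-2|z|}$ in $W^{2,\infty}$. Hence $v_{xx}\le-\frac15$ for $|z|\le\ell$, and $v<v(\xi)$ for $|z|\ge\ell$. So $\xi$ is unique. It is continuous in $t$ because $v\in C([1,T];H^2)$. Since $v_{xt}$ is bounded, for $s$ close to $t$ we get
\[
\tfrac15|\xi(t)-\xi(s)|\le|v_x(t,\xi(s))|=|v_x(t,\xi(s))-v_x(s,\xi(s))|\le C|t-s| .
\]
By (\ref{P}), $\dot\alpha=6v_t(t,\xi)=-2P_x(t,\xi)=\frac32(\trho-\rho)$.

The Lipschitz function $V=a-\ta$ vanishes on $x=\xi(t)$. Thus $h^{-1}\int_0^hV\,dz\to0$ as $h\to0$ from either side. Its time derivative $h^{-1}\int_0^h(V_t+\dot\xi V_x)\,dz$ converges boundedly to the corresponding one-sided trace of $V_t+\dot\xi V_x$. Both traces therefore vanish for almost every $t$. At $\xi+$ we have $a=\ta=\alpha$ and $g=\tg=\gamma$, so (\ref{ax}) and (\ref{at}) give
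\[
V_x=6\gamma-2\alpha,\qquad V_t+\alpha V_x=3\gamma^2-\tfrac32(\rho+\trho).
\]
Consequently $(2\alpha-6\gamma)\beta=3\gamma^2-\frac32(\rho+\trho)$. The trace at $\xi-$ gives the same relation with $\tga$ in place of $\gamma$. In both relations the coefficient of $\beta$ is at least $\frac32$, and (\ref{mod}) follows. As $S\le3\|G\|_{L^\infty}^2$, the bound on $\dot\xi$ follows too.

Lastly, $\|\varphi(\cdot-\xi(1))-\varphi(\cdot-1)\|_{L^2}\le C\eps$ by Lemma \ref{le-short} (ii) and (\ref{d}). Hence $|\xi(1)-1|\le\ell/2$, and then $\xi(t)\ge3t/4$.
\end{proof}

We now estimate $G$ in three regions, starting behind the crest. Let
\[
\tilde I(t)=\int_{-\infty}^0\tg^2dz,\qquad J(t)=\int_{-\infty}^0e^z\tg_-^2\,dz .
\]
The decay of $J$ plays the role that the decay of the negative momentum plays in \cite{K-M}. It is an integrated counterpart of the monotonicity of $e^x\tg$ along characteristics observed in \cite{L-Y-Y}.

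\begin{lemma}\label{le-left}
On $[1,T]$,
\begin{equation}
\frac{d\tilde I}{dt}\le\beta\tga^2+\tfrac23\tga^3-\alpha\trho\le\gamma_+^3-\tfrac12\trho . \label{left}
\end{equation}
Moreover $J(t)\le C\eps^2$ and $\int_1^T\gamma_-^2\,dt\le C\eps^{4/3}$.
\end{lemma}

\begin{proof}
The first inequality in (\ref{left}) is (\ref{bt2}) integrated over $x<\xi$. The second holds because, by (\ref{mod}) and (\ref{jump}),
\[
\beta\tga^2+\tfrac23\tga^3\le\big(\tfrac23+2\tga\big)\tga^3\le\tga_+^3\le\gamma_+^3 .
\]
Next we integrate (\ref{bt-}) against $e^z$ over $x<\xi$. The interior terms containing $\ta$ cancel, and
\[
\dot J\le\beta\tga_-^2-\tfrac23\tga_-^3+\int_{-\infty}^0e^z\big(\tfrac23\tg_--\dot\xi\big)\tg_-^2\,dz\le-\tfrac12\tga_-^3-\tfrac12J .
\]
The map $u\mapsto\tg$ is linear and bounded on $L^2$, and it sends $\varphi(\cdot-1)$ to a nonnegative function. Hence $J(1)\le C\eps^2$ by Lemma \ref{le-short} (ii). It follows that
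\[
e^{t/2}J(t)+\frac12\int_1^te^{s/2}\tga_-^3\,ds\le C\eps^2 .
\]
Since $\gamma_-\le\tga_-$, H\"older's inequality completes the proof.
\end{proof}

The perturbation which reaches the crest from the right is measured by
\[
f(t)=R(t,\xi+2\ell)^{1/2}=\Big(\int_{2\ell}^\infty e^{2\ell-z}g^2dz\Big)^{1/2}\le\kappa .
\]

\begin{lemma}\label{le-far}
For $1\le t\le T$ and $r\in\R$,
\begin{gather}
\int_{\xi+2\ell}^\infty\Theta\big(x-\tfrac t2-r\big)g(t,x)^2dx\le C\tau(r)^2, \label{far1}\\
\int_{2\ell}^\infty g(t)^2dz+\int_t^Tf(s)^2ds\le C\tau(t/4)^2. \label{far2}
\end{gather}
In addition, $\int_1^Tf\,dt\le C\|w_0\|_B$.
\end{lemma}

\begin{proof}
Let $\Psi(z)=(1-e^{-(z-\ell)/2})_+^6$ and $\psi=\Psi(z)\Theta(x-\frac t2-r)$. The function $e^{z/2}\Psi'$ is nondecreasing, and
\begin{equation}
(1-e^{-z})\Psi'\ge3e^{-z}\Psi . \label{Psi}
\end{equation}
In view of (\ref{Theta}), $e^{x/2}\psi_x$ is nonnegative and nondecreasing in $x$. Hence
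\[
\int_{-\infty}^xe^{x'-x}\psi_x(x')\,dx'\le2\psi_x(x).
\]
Using $a\le e^{-z}+\kappa$ and Fubini's theorem, we find
\[
\int\psi_xaR\,dx\le\int\big(e^{-z}\psi+2\kappa\psi_x\big)g^2dx .
\]
Therefore (\ref{b2}) and (\ref{small}) give
\begin{align*}
\frac d{dt}\int\psi g^2&\le\int\Big[\Psi'\Theta\,(e^{-z}-1+5\kappa)+\Psi\Theta'\big(e^{-z}-\tfrac12+4\kappa\big)+e^{-z}\Psi\Theta\Big]g^2\\
&\le\int\Big[-\tfrac34(1-e^{-z})\Psi'+\tfrac32e^{-z}\Psi\Big]\Theta g^2\le-\frac14\int(1-e^{-z})\Psi'\Theta g^2 .
\end{align*}
Here we used $5\kappa\le\frac14(1-e^{-\ell})$, (\ref{Theta}) and (\ref{Psi}).

At $t=1$ the weight $\psi$ is supported in $x>1$, where the peakon $\varphi(\cdot-1)$ does not contribute to $g$. So $\int\psi g^2\le C\tau(r)^2$ at $t=1$, by Lemma \ref{le-short} (ii). For $z\ge2\ell$ we have $\Psi\ge1/C$ and $(1-e^{-z})\Psi'\ge e^{-z}/C$. This proves (\ref{far1}). It also proves (\ref{far2}) on taking $r=t/4$, since $\Theta(x-\frac s2-\frac t4)\ge\frac12$ when $s\ge t$ and $x\ge\xi(s)\ge3s/4$.

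For $r>0$ we have $\tau(r)\le e^{-r/8}\|w_0\|_{L^2}+\|w_0\|_{L^2(r/2,\infty)}$. The Cauchy-Schwarz inequality on dyadic time intervals now gives
\[
\int_1^Tf\,dt\le C\sum_{j\ge0}2^{j/2}\tau(2^{j-2})\le C\|w_0\|_B . \qedhere
\]
\end{proof}

It remains to treat the region just ahead of the crest. Let $\chi(z)$ be equal to $1$ on $[0,2\ell]$, to $0$ on $[3\ell,\infty)$, and affine in between. Define
\[
\Pi=\int_0^\infty\chi e^{6z}g_+\,dz,\qquad N=\int_0^\infty\chi g_-\,dz,\qquad Q^\pm=\int_0^{2\ell}g_\pm^2\,dz,\qquad Q=Q^++Q^- .
\]
By (\ref{d}) and $d(1)\le C\eps$,
\begin{equation}
\Pi(1)+N(1)+|\alpha(1)-1|\le C\eps,\qquad \tilde I(1)\le C\eps^2 . \label{init}
\end{equation}

\begin{lemma}\label{le-near}
On $[1,T]$,
\begin{align}
\frac d{dt}(\Pi+\tilde I)&\le-\tfrac12\gamma_+^2-\tfrac32Q^+-\tfrac12\trho+C\kappa S+C\int_{2\ell}^{3\ell}g_+\,dz, \label{near1}\\
\frac d{dt}(\Pi+\tilde I+N)&\le-\tfrac14S+\gamma_-^2+Cf. \label{near2}
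\end{align}
\end{lemma}

\begin{proof}
Apply (\ref{move}) to (\ref{b+}) with $Y=\xi$ and $\psi=\chi e^{6z}$. This gives
\[
\dot\Pi\le-\beta\gamma_+-\tfrac12\gamma_+^2+\int_0^\infty\psi\Big[6(a-\dot\xi)g_+-3g_+^2+\tfrac32g_+^2\Big]dz+C\int_{2\ell}^{3\ell}g_+\,dz,
\]
where the last term accounts for $\chi'$. By (\ref{shape}) and (\ref{mod}), $a-\dot\xi\le-\beta\le2S$. Adding (\ref{left}) and using $|g|\le\kappa$, we obtain (\ref{near1}).

Next apply (\ref{move}) to (\ref{b-}) with $\psi=\chi$:
\[
\dot N\le-\beta\gamma_-+\tfrac12\gamma_-^2-\tfrac32Q^-+\frac32\int_0^{3\ell}R\,dz+C\int_{2\ell}^{3\ell}g_-\,dz .
\]
For $0\le z\le3\ell$ we have $R\le Q+2f^2$. Also $\frac92\ell\le\frac12$ and $\int_{2\ell}^{3\ell}|g|\,dz\le Cf$. Hence
\[
\dot N\le\tfrac12\gamma_-^2-\tfrac32Q^-+\tfrac12Q+C\kappa S+Cf .
\]
Together with (\ref{near1}), this yields
\[
\frac d{dt}(\Pi+\tilde I+N)\le-\tfrac12\gamma^2-Q-\tfrac12\trho+C\kappa S+\gamma_-^2+Cf .
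\]
Since $Q\ge\rho-f^2$ and $C\kappa\le\frac14$, inequality (\ref{near2}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
On $[0,1]$ the assertions follow from $d\le C\eps$ and (\ref{d}). We claim that (\ref{boot}) with $\delta=\delta_0$ implies
\begin{equation}
\int_\R G^2\le C\eps^{3/2},\qquad|\alpha-1|\le C\eps\qquad\text{on }[1,T]. \label{goal}
\end{equation}
Granting this, (\ref{d}) gives $d\le C\eps^{3/4}\le\delta_0/2$ on $[1,T]$ if $\eps_0$ is small. By continuity of $d$, (\ref{boot}) and (\ref{goal}) then hold for every $T$. Since $M_1=\alpha/6$, the theorem follows from (\ref{d}) and (\ref{Linf}). We prove (\ref{goal}) separately in the two cases.

\medskip
\emph{Case} (H1). Integrating (\ref{near2}) and using (\ref{init}) and Lemmas \ref{le-left} and \ref{le-far}, we get
\begin{equation}
\sup_{[1,T]}(\Pi+N)+\int_1^TS\,dt\le C\eps . \label{key}
\end{equation}
By (\ref{mod}) and (\ref{init}), this gives $|\alpha-1|\le C\eps$. From (\ref{key}), (\ref{far2}) and $J\le C\eps^2$ we also have
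\[
\int_0^1G_+\,dz+\int_{-1}^1G_-\,dz\le C\eps .
\]
Apply Lemma \ref{le-int} to $G$ at a point of $[0,2\ell]$. The interval it provides lies in $(0,1)$ for a positive value and in $(-1,1)$ for a negative value. Therefore $|g|\le C\sqrt\eps$ on $(0,2\ell)$, and in particular $|\gamma|\le C\sqrt\eps$. It follows from (\ref{key}) and (\ref{left}) that
\[
Q\le C\sqrt\eps\,(\Pi+N)\le C\eps^{3/2},\qquad \tilde I\le C\eps^2+C\sqrt\eps\int_1^TS\,dt\le C\eps^{3/2}.
\]
The region $z>2\ell$ contributes at most $C\eps^2$ to $\int G^2$, by (\ref{far2}). This proves (\ref{goal}).

\medskip
\emph{Case} (H2). Now $D=\frac23(3E_2)^{3/2}-E_3$ is conserved. By (\ref{E}) at $t=1$,
\[
D=\frac23\Big[\Big(\alpha^2+3\int G^2\Big)^{3/2}-\alpha^3\Big]-\int(3A-G)G^2\le C\eps^2 .
\]
At any time in $[1,T]$, (\ref{E}) also gives
\begin{equation}
3\int(\alpha-A)G^2+\int G^3=3\alpha E_2-\frac{\alpha^3}3-E_3\le D, \label{deficit}
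\end{equation}
because the middle expression, as a function of $\alpha>0$, is largest when $\alpha^2=3E_2$.

We claim that $G_-\le C\eps^{2/3}$ for $|z|\le1$. For $-1\le z\le0$ this follows from $J\le C\eps^2$ and Lemma \ref{le-int}. In particular $\gamma_-\le C\eps^{2/3}$. For $z>0$ we write (\ref{gy}) as
\[
e^{-x}g(x)=\int_\R\big(e^{-x'}-se^{-2x'}\big)_+\,y(t,dx'),\qquad s=e^x .
\]
This is nonnegative for $x\ge x_0(t)$, which settles the claim if $x_0(t)\le\xi$. Suppose $x_0(t)>\xi$. On $0<s\le e^{x_0(t)}$ the kernel is affine in $s$ when $x'\ge x_0(t)$. It is convex in $s$ when $x'<x_0(t)$, and there $y\le0$. So $e^{-x}g$ is a concave function of $s$ on this interval. Hence $e^{-x}g\ge\min(e^{-\xi}\gamma,0)$ on $[\xi,x_0(t)]$. Thus $g_-\le e^z\gamma_-$ for $z>0$, and the claim is proved.

It follows that $\int G_-^3\le C\eps^2+\kappa\int_{|z|>1}G^2$. Inserting this and (\ref{shape}) in (\ref{deficit}), we obtain
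\[
\int_\R\min(|z|,1)G^2dz+\int_\R|G|^3dz\le C\eps^2 .
\]
We use H\"older's inequality on $|z|\le\sqrt\eps$ and the first integral elsewhere:
\[
\int G^2\le(2\sqrt\eps)^{1/3}(C\eps^2)^{2/3}+C\eps^{-1/2}\eps^2\le C\eps^{3/2}.
\]
Finally $\alpha^2=3E_2(u_0)-3\int G^2=1+O(\eps)$, and (\ref{goal}) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Theorem \ref{th1}, condition (\ref{boot}) holds for all $T$ with $\delta=C\eps^{3/4}$, so that $\kappa=C\sqrt\eps$. By (\ref{key}), $S\in L^1(1,\infty)$. Hence (\ref{mod}) shows that $\alpha(t)$ has a limit $c_*=1+O(\eps)$ and that $\xi(t)/t\to c_*$. Choose times $s_n\to\infty$ with $S(s_n)\to0$.

Let $I=\int_0^\infty g^2dz$. By (\ref{b2}) and (\ref{move}),
\[
\dot I\le-\beta\gamma^2-\tfrac23\gamma^3+\alpha\rho\le CS .
\]
By (\ref{far2}), $I(s_n)\le C\rho(s_n)+C\tau(s_n/4)^2\to0$. Therefore $I(t)\to0$.

Behind the crest, fix $s\ge1$ and $L>0$, and for $t\ge s$ let
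\[
\psi=\Theta\big(x-\xi(s)-4\kappa(t-s)+L\big).
\]
By (\ref{Theta}) and Fubini's theorem, $\int_{-\infty}^\xi\psi_x\tR\le2\int_{-\infty}^\xi\psi_x\tg^2$. Since $\dot\xi-4\kappa\ge\frac12$, we also have $\psi_x\le e^{-z/2-(t-s)/4-L/2}$. Now integrate (\ref{bt2}) against $\psi$. Estimating the boundary term as in (\ref{left}) and using $\ta\le e^z+\kappa$, we get
\begin{align*}
\frac d{dt}\int_{-\infty}^\xi\psi\tg^2&\le\gamma_+^3+\int_{-\infty}^\xi\psi_x\Big[\big(\ta-4\kappa-\tfrac23\tg\big)\tg^2+\ta\tR\Big]\\
&\le\gamma_+^3+\int_{-\infty}^\xi\psi_xe^z(\tg^2+\tR)\le S+Ce^{-(t-s)/4-L/2}.
\end{align*}
At $t=s$ the integral on the left is at most $e^{L/2}(\trho(s)\tilde I(s))^{1/2}$. For large $t$ we have $\psi\ge\frac12$ on $x\ge8\kappa t$. Hence
\[
\limsup_{t\to\infty}\int_{8\kappa t}^{\xi(t)}\tg^2dx\le C\Big(e^{L/2}\trho(s)^{1/2}+\int_s^\infty S\,dt+e^{-L/2}\Big).
\]
Taking $s=s_n\to\infty$ and then $L\to\infty$, we conclude that $\|G\|_{L^2(x>8\kappa t)}\to0$.

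By (\ref{ax}),
\[
u-\alpha e^{-|z|}=
\begin{cases}
3\int_0^ze^{z'-z}G\,dz'-G,& z>0,\\[2pt]
3\int_z^0e^{z-z'}G\,dz'-G,& z<0.
\end{cases}
\]
Young's inequality gives $\|u-\alpha\varphi(\cdot-\xi)\|_{L^2(x>8\kappa t)}\le4\|G\|_{L^2(x>8\kappa t)}\to0$. Since $\alpha\to c_*$, the proof is complete.
\end{proof}

\section{Proof of optimality and instability}

The first part of Theorem \ref{th3} comes from the collision of two peakons. The second follows by combining the lemmas of Section 3 with the conservation law (\ref{b0}).

\begin{proof}[Proof of Theorem \ref{th3} (i)]
The solution is the two-peakon $u=m_1\varphi(x-x_1)+m_2\varphi(x-x_2)$ of \cite{D-H-H}. With $\lambda=e^{x_1-x_2}$, its parameters satisfy
\[
\dot x_1=m_1+m_2\lambda,\qquad \dot x_2=m_2+m_1\lambda,\qquad \dot m_2=-\dot m_1=2m_1m_2\lambda ,
\]
and initially $(m_1,m_2,\lambda)=(1,\eps,e^{-1})$. Thus $\dot\lambda=\lambda(1-\lambda)(m_1-m_2)$, and
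\[
m_1+m_2=1+\eps,\qquad m_1m_2(1-\lambda)^2=\eps(1-e^{-1})^2 .
\]
As long as $m_1>m_2$, we have $\lambda\ge e^{-1}$ and $m_1m_2\ge\eps$, so $\dot m_2\ge2\eps/e$. Hence $m_1=m_2$ at some time $t$. Since $\dot m_2\le4m_2$, this time exceeds $1$ for small $\eps$.

At that time $1-\lambda=2(1-e^{-1})\sqrt\eps/(1+\eps)$, so $h=x_2-x_1$ is comparable to $\sqrt\eps$. On $(x_1,x_2)$ we have $u=1+O(\sqrt\eps)$ and $u_x=O(\sqrt\eps)$. Given $b$, choose an open half of this interval which does not contain $b$. On it, $\varphi(\cdot-b)$ is monotone and equal to the absolute value of its derivative. Moreover, it is either at most $\frac23$ throughout or at least $\frac12$ throughout. In the first case $u-\varphi(\cdot-b)\ge\frac14$ there. In the second case $u-\varphi(\cdot-b)$ is monotone there, with slope at least $\frac14$ in absolute value. In both cases its $L^2$ norm is at least $h^{3/2}/C$ and its $L^\infty$ norm is at least $h/C$.
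\end{proof}

\begin{proof}[Proof of Theorem \ref{th3} (ii)]
Take $0\le\mu\in C_c^\infty(1,2)$ with $\int\mu=1$, and set
\[
\mu_n(x)=\frac2{nx}\,\mu\Big(\frac{\log x}n\Big)\ \ (x>0),\qquad\mu_n(x)=0\ \ (x\le0),\qquad w_n=-p*\mu_n .
\]
Then $\int\mu_n=2$, the support of $\mu_n$ lies in $[e^n,e^{2n}]$, and $|\partial_x^k\mu_n|\le C_k/(nx)$. Hence $w_n$ is smooth, decays like $e^{-|x|}$ with all its derivatives, and satisfies
\[
\int_\R(1+|x|)|\partial_x^kw_n|^2dx\le C_k/n .
\]
Let $u$ be the entropy solution of Lemma \ref{le-CK} with $u_0=\varphi+w_n$, and put $\eps=\|w_n\|_{L^2}$. Fix $\delta\le\delta_0$. Suppose that $\eps\le\delta$ and that $d(t)\le\delta$ for all $t$. Then all lemmas of Section 3 apply for every $T$. We show that this is impossible if $\delta$ is a small absolute constant and $n$ is large.

\medskip
\emph{Step 1: $g\le0$ for $z>\ell$ and $t\ge1$.} Let $Y(t)=(\xi(1)+\ell)t$ for $t\le1$, and $Y(t)=\xi(t)+\ell$ for $t\ge1$. For $t<1$ we have $Y\ge t$, so Lemma \ref{le-short} (ii) gives
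\[
a(t,Y)\le1+C\eps\le1+\ell/2\le\dot Y .
\]
For $t>1$ we have $a(t,Y)\le e^{-\ell}+\kappa\le\dot Y$. Thus, when (\ref{move}) is applied to (\ref{b+}) with $\psi=e^{-x}$, the boundary term is nonpositive. Since $a$ and $g$ are bounded on strips, on each bounded time interval there is $K$ such that
\[
\frac d{dt}\int_Y^\infty e^{-x}g_+\,dx\le K\int_Y^\infty e^{-x}g_+\,dx .
\]
By (\ref{gy}) the integral vanishes at $t=0$. Hence it vanishes for all $t$.

\medskip
\emph{Step 2: $\int_1^\infty S\,dt\le C\delta$.} By Step 1 the last term of (\ref{near1}) is zero. Using also (\ref{init}) and Lemma \ref{le-left}, we get
\[
\int_1^T(\gamma^2+\trho)\,dt\le C\eps+C\kappa\int_1^TS\,dt .
\]
By (\ref{mod}) and (\ref{d}),
\[
\int_1^T\rho\,dt=\int_1^T\trho\,dt+\tfrac23\big(\alpha(1)-\alpha(T)\big)\le\int_1^T\trho\,dt+C\delta .
\]
Since $\kappa$ is small, the claim follows.

\medskip
\emph{Step 3: the mass $m(t)=\int_{\xi(t)}^\infty g\,dx$ satisfies $|m(1)|\le C\delta$.} Multiply (\ref{far1}) by $e^{r/2}$ and let $r\to\infty$. Since $\xi(t)\ge3t/4$, monotone convergence gives
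\[
\int_{2\ell}^\infty e^{z/2}g^2dz\le Ce^{-t/8}\int_\R e^{x/2}w_n^2\,dx<\infty .
\]
Hence $m(t)$ is well defined, and $\int_{2\ell}^\infty|g|\,dz\to0$ as $t\to\infty$. As $\|G\|_{L^2}\le\delta$, we obtain $\limsup_{t\to\infty}|m(t)|\le\delta$. On the other hand, (\ref{b0}) gives
\[
\dot m=-\beta\gamma-\tfrac12\gamma^2+\tfrac32\rho .
\]
Thus $|\dot m|\le CS$, and Step 2 yields the claim.

\medskip
\emph{Step 4: $m(1)$ is close to $-1$.} Let $\zeta(x)=\min(1,(x-2)_+)$. For $0\le t\le1$, Lemma \ref{le-short} (ii) gives $\|g(t)\|_{L^2(x>2)}\le C\eps$. Using $\|G(1)\|_{L^2}\le C\eps$ and then (\ref{b0}), we find
\[
m(1)=\int\zeta g(1,x)\,dx+O(\eps)=\int\zeta g(0,x)\,dx+O(\eps).
\]
By (\ref{gy}),
\[
\int\zeta g(0,x)\,dx=-\int\mu_n(x')\int_0^\infty\zeta(x'-s)(e^{-s}-e^{-2s})\,ds\,dx'\longrightarrow-1
\]
as $n\to\infty$.

\medskip
Fix $\delta$ so small that $C\delta\le\frac12$ in Step 3. For all large $n$, Steps 3 and 4 contradict each other, and therefore $\sup_td(t)>\delta$. Since $\|\cdot\|_X\le\|\cdot\|_{L^2}$, the theorem follows after discarding finitely many $n$.
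\end{proof}

\begin{remark}
We close with two comments.

(1) In the setting of \cite{L-L}, let $M_i$ and $m_i$ be the local maxima and minima of $v$, in decreasing order. The quadratic identity of that paper gives $12\sum_{i\ge2}(M_i^2-m_{i-1}^2)\le E_2-12M_1^2=\int G^2$. So this sum is $O(c^2\eps^{3/2})$, in place of the bound $2c^2\sqrt\eps$ found there.

(2) The norm $\|\cdot\|_B$ controls the norm of $L^1(0,\infty)$, while the functions $w_n$ tend to zero in $L^r$ for every $r>1$. We do not know whether smallness of $u_0-c\varphi$ in $L^1\cap L^2$ alone implies stability.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{A-H}\textsc{S. Agmon and L. H\"ormander,} Asymptotic properties of solutions of differential equations with simple characteristics, \textit{J. Analyse Math.,} \textbf{30} (1976), 1--38.

\bibitem{A-F-P}\textsc{L. Ambrosio, N. Fusco and D. Pallara,} Functions of Bounded Variation and Free Discontinuity Problems, \textit{Oxford University Press,} 2000.

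\bibitem{C-H}\textsc{R. Camassa and D. Holm,} An integrable shallow water equation with peaked solitons, \textit{Phys. Rev. Lett.,} \textbf{71} (1993), 1661--1664.

\bibitem{Co-K}\textsc{G. M. Coclite and K. H. Karlsen,} On the well-posedness of the Degasperis-Procesi equation, \textit{J. Funct. Anal.,} \textbf{233} (2006), 60--91.

\bibitem{C-S}\textsc{A. Constantin and W. A. Strauss,} Stability of peakons, \textit{Comm. Pure Appl. Math.,} \textbf{53} (2000), 603--610.

\bibitem{Da}\textsc{C. M. Dafermos,} Hyperbolic Conservation Laws in Continuum Physics, 4th ed., \textit{Springer, Berlin,} 2016.

\bibitem{D-H-H}\textsc{A. Degasperis, D. D. Holm and A. N. W. Hone,} A new integrable equation with peakon solutions, \textit{Theoret. and Math. Phys.,} \textbf{133} (2002), 1463--1474.

\bibitem{D-P}\textsc{A. Degasperis and M. Procesi,} Asymptotic integrability, in Symmetry and Perturbation Theory, \textit{World Scientific} (1999), 23--37.

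\bibitem{E-L-Y}\textsc{J. Escher, Y. Liu and Z. Yin,} Global weak solutions and blow-up structure for the Degasperis-Procesi equation, \textit{J. Funct. Anal.,} \textbf{241} (2006), 457--485.

\bibitem{Ka1}\textsc{A. Kabakouala,} Stability in the energy space of the sum of $N$ peakons for the Degasperis-Procesi equation, \textit{J. Differential Equations,} \textbf{259} (2015); arXiv:1601.07674.

\bibitem{Ka2}\textsc{A. Kabakouala,} A remark on the stability of peakons for the Degasperis-Procesi equation, \textit{Nonlinear Anal.,} \textbf{132} (2016); arXiv:1601.06994.

\bibitem{Kh}\textsc{B. Khorbatly,} Asymptotic stability of the Degasperis-Procesi antipeakon-peakon profile, \textit{Nonlinear Anal. Real World Appl.,} \textbf{64} (2022).

\bibitem{K-M}\textsc{B. Khorbatly and L. Molinet,} On the orbital stability of the Degasperis-Procesi antipeakon-peakon profile, \textit{J. Differential Equations,} \textbf{269} (2020); arXiv:1912.10895.

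\bibitem{Kr}\textsc{S. N. Kruzhkov,} First order quasilinear equations in several independent variables, \textit{Math. USSR-Sb.,} \textbf{10} (1970), 217--243.

\bibitem{Le}\textsc{N. Leger,} $L^2$ stability estimates for shock solutions of scalar conservation laws using the relative entropy method, \textit{Arch. Ration. Mech. Anal.,} \textbf{199} (2011), 761--778.

\bibitem{L-L}\textsc{Z. Lin and Y. Liu,} Stability of peakons for the Degasperis-Procesi equation, \textit{Comm. Pure Appl. Math.,} \textbf{62} (2009), 125--146; arXiv:0712.2007.

\bibitem{L-Y}\textsc{Y. Liu and Z. Yin,} Global existence and blow-up phenomena for the Degasperis-Procesi equation, \textit{Comm. Math. Phys.,} \textbf{267} (2006), 801--820.

\bibitem{Lu}\textsc{H. Lundmark,} Formation and dynamics of shock waves in the Degasperis-Procesi equation, \textit{J. Nonlinear Sci.,} \textbf{17} (2007), 169--198.

\bibitem{L-Y-Y}\textsc{Z. Luo, W. Ye and Z. Yin,} A sharp criterion for finite-time blow-up and global existence in the Degasperis-Procesi equation, preprint (2026), arXiv:2611.39877.

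\bibitem{M-M}\textsc{Y. Martel and F. Merle,} Asymptotic stability of solitons for subcritical generalized KdV equations, \textit{Arch. Ration. Mech. Anal.,} \textbf{157} (2001), 219--254.

\bibitem{Mo}\textsc{L. Molinet,} A rigidity result for the Holm-Staley $b$-family of equations with application to the asymptotic stability of the Degasperis-Procesi peakon, \textit{Nonlinear Anal. Real World Appl.,} \textbf{50} (2019), 675--705.

\bibitem{P-W}\textsc{R. L. Pego and M. I. Weinstein,} Asymptotic stability of solitary waves, \textit{Comm. Math. Phys.,} \textbf{164} (1994), 305--349.

\bibitem{Y}\textsc{Z. Yin,} Global solutions to a new integrable equation with peakons, \textit{Indiana Univ. Math. J.,} \textbf{53} (2004), 1189--1210.

\end{thebibliography}
\end{document}
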